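\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{On equilibrium states and fermion grading symmetry\\ of continuous systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Al}{\mathcal A}
\newcommand{\Fo}{\mathfrak F}
\newcommand{\vM}{\mathfrak M}
\newcommand{\vN}{\mathfrak N}
\newcommand{\Li}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{df}{Definition}

\begin{document}
\maketitle

\begin{abstract}
We consider Fermi and Bose gases in $\R^\nu$ with a superstable pair potential that is smooth or of Lennard-Jones type. There is no ultraviolet cutoff, and the positive temperature and the chemical potential are arbitrary. We prove that the Gibbs variational principle and the KMS condition are equivalent: a translation invariant state minimizes the mean free energy if and only if it is a tempered KMS state for a time evolution solving the Heisenberg equation. Both conditions are equivalent to stability under local operations.

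The time evolution is shown to be the limit of one state-independent family of local evolutions. For Fermi gases every tempered KMS state, translation invariant or not, is even, and its center equals that of the outside of any bounded region.
\end{abstract}

\section{Introduction}

According to the univalence superselection rule \cite{WWW}, odd fermion fields have no expectation value in a physical state. For translation invariant states this is a theorem; see \cite{LR1} and Example 5.2.21 of \cite{BR}. Moriya \cite{M} asked what is left of it without invariance. He excluded macroscopic breaking of fermion grading in all graded quasi-local systems. For lattice systems he also compared the center of a temperature state with the centers of its outside systems, and related noneven KMS states to a failure of local thermal stability.

His thermal results rest on the equilibrium theory of lattice systems. The central theorem of that theory identifies the thermodynamic notion of equilibrium, minimal free energy, with the dynamical one, the KMS condition \cite{HHW}. For spins it is due to Lanford and Robinson \cite{LR2} and Araki \cite{A}, and for lattice fermions to Araki and Moriya \cite{AM1}. Local stability was added in \cite{AS,Se,AM2}. For classical particles in the continuum there is a corresponding theory of Gibbs measures \cite{Ru1,Ge}. To our knowledge, neither half of the equivalence has been proved at general temperature and density for interacting quantum particles in the continuum. We prove both halves, and then answer Moriya's question for these systems.

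Let us review what is known in the continuum. The interacting dynamics is not expected to act continuously on the usual quasi-local algebra, even for fermions; see \cite{Si2}. Limits of time correlation functions were postulated in \cite{DS}, constructed for dilute gases in \cite{Ru2}, and obtained by compactness for superstable Bose gases in \cite{Pa}. They give a time evolution on a Hilbert space that may be larger than the GNS space of the state; see \S 6.3.4 of \cite{BR}. Fermions with an ultraviolet-regularized interaction have a $C^*$-dynamics \cite{NT,GNRS,HLS}. Without regularization the dynamics acts on enlarged algebras \cite{Bu,Si1}, where the KMS property of limit states was left open. A Lieb--Robinson bound for one-dimensional continuum fermions is given in \cite{LLS}, and DLR equations for the path representation of the Bose gas in \cite{BDM}. The closest earlier work is that of Deuchert, Lampart and Lemm \cite{DLM}, who prove the KMS property for limits of Gibbs states of lattice bosons.

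Our main result is the equivalence of the variational principle, the KMS condition and stability under local operations (Theorem \ref{thm:EQ}). It applies to every minimizer of the mean free energy, including coexisting phases and phases with broken gauge symmetry. The potentials allowed include the $12$--$6$ Lennard-Jones potential in three dimensions, the customary model of helium.

The proof has three ingredients. First, detailed balance between removing and inserting one particle yields local regularity of Gibbs states, for both statistics (Proposition \ref{pro:REG}). Equilibrium inequalities were used to bound high momenta in a regularized model in \cite{Na}. Second, the Heisenberg equation determines the time evolution of a regular temperature state (Proposition \ref{pro:DYN}). As in \cite{KVS,DLM}, we truncate unbounded terms and use a Lieb--Robinson bound. The Lennard-Jones tail is too long to be discarded in this step, and we remove it by showing that it is almost conserved. Third, the variational principle is reached through a perturbation argument in the spirit of \cite{LR2} and a smooth replacement of the gas in a large box.

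For Fermi gases we conclude that fermion grading is unbroken in all tempered KMS states, and we obtain a continuum form of Moriya's result on centers (Theorem \ref{thm:EVEN}). A related rigidity of odd operators at positive temperature on the lattice was found by Hastings \cite{Ha}. Hard cores and Coulomb forces are not covered here.

\section{Notation and some known results}

Fix $\nu,q\ge1$, $\beta>0$ and $\mu\in\R$. For a Borel set $I\subset\R^\nu$ let $\Fo_I$ be the Fermi or Bose Fock space over $L^2(I)\otimes\mathbb C^q$. Spin indices are suppressed. Listing the particles in $I$ first gives $\Fo_{\R^\nu}=\Fo_I\otimes\Fo_{I^c}$. For bounded $I$ put $\Al_I=B(\Fo_I)\otimes1$. Let $\Al$ be the $C^*$-algebra generated by all $\Al_I$, and $\Al_{I^c}$ the one generated by the $\Al_J$ with $J\cap I=\emptyset$. The grading $\Theta$ is ${\rm Ad}(-1)^N$ for fermions and the identity for bosons. Homogeneous elements of disjoint regions anticommute if both are odd, and commute otherwise.

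States and representations are always taken normal on each $\Al_I$. \emph{Invariant} means invariant under the translations in $\Z^\nu$. Invariant states are even. The entropy of the density matrix of $\omega$ on $\Fo_I$ is denoted $S_I(\omega)$.

For $z\in\Z^\nu$ let $Q_z$ be the unit cell and $D_z$ the open ball of radius $r_0=\sqrt\nu+1$ centered at $z$. The ball of radius $R$ about $0$ is $B(R)$, and $\la x\ra=1+|x|$. We write $\gamma$ for the configuration of particle positions and $N_z$ for the number of its points in $Q_z$. Functions of $\gamma$ act in every representation. The annihilation field $a(x)$ satisfies, for $G\ge0$,
\begin{equation}\label{eq:CAMP}
\int\la a(x)\psi,G(x,\gamma)a(x)\psi\ra\,dx
=\Bigl\la\psi,\sum_{x\in\gamma}G(x,\gamma\setminus x)\,\psi\Bigr\ra .
\end{equation}

The pair potential $V$ is real, even, and smooth away from $0$. We assume the following.
\begin{itemize}
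\item[V1.] For some $c_1>0$ and $c_2\ge0$, every finite $\gamma$ satisfies
$\sum_{\{x,y\}\subset\gamma}V(x-y)\ge\sum_z(c_1N_z^2-c_2N_z)$.
\item[V2.] For some $\sigma>2\nu-1$ and all $\alpha$, we have
$|\partial^\alpha V(x)|\le C_\alpha|x|^{-\sigma-\min(1,|\alpha|)}$ when $|x|\ge1$.
\item[V3.] Either $V$ is smooth at $0$ (the \emph{smooth case}), or, as $x\to0$, $|x|^2V(x)\to+\infty$ and each $\partial^\alpha V$ is bounded by a power of $|x|^{-1}$ (the \emph{singular case}).
\end{itemize}
The potential $|x|^{-12}-|x|^{-6}$ in $\R^3$ satisfies these conditions; for V1 see \cite{Ru1}.

For a bounded open set $\Lambda$, the Hamiltonian $H_\Lambda$ on $\Fo_\Lambda$ is defined on $n$ particles by the quadratic form of
\[
\sum_i(-\Delta_i-\mu)+\sum_{i<j}V(x_i-x_j)
\]
on the functions in $H^1_0(\Lambda^n)$ of finite potential energy. By V1 it exceeds the kinetic energy plus $c_\Lambda N^2-CN$, so $e^{-sH_\Lambda}$ has finite trace for all $s>0$.

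Put
\[
\Phi(x,\gamma)=\sum_{y\in\gamma}V(x-y)-\mu,\qquad
\tilde N_z=\sum_{z'}\la z-z'\ra^{-\sigma}N_{z'} .
\]
Let $r(x,\gamma)=\min\{1,{\rm dist}(x,\gamma)\}$ in the singular case and $r=1$ in the smooth case.

\begin{df}
A vector $\psi$ in a representation of $\Al$ is \emph{tempered} if for each $k\ge1$ the quantity
\begin{equation}\label{eq:TEMP}
\|N_z^k\psi\|^2
+\Bigl\la\psi,\sum_{x\in\gamma\cap Q_z}r(x,\gamma\setminus x)^{-k}\psi\Bigr\ra
+\|a(\cdot)\psi\|_{H^k(D_z)}^2
\end{equation}
is bounded uniformly in $z$. A state is tempered if its GNS vector is.
\end{df}

Each term of (\ref{eq:TEMP}) is a closed positive form affiliated with a local algebra. It is therefore an affine and lower semicontinuous function of the state.

Choose real $\chi_z\in C_c^\infty(D_z)$, translates of one function, with $\sum_z\chi_z^2=1$. Let $t_z$ be the operator of the closure of the form $\int\chi_z^2|\nabla f|^2$. Define
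\[
T_z=d\Gamma(t_z),\qquad
U_{zz'}=\frac12\sum_{x\in\gamma\cap Q_z}\ \sum_{y\in\gamma\cap Q_{z'},\,y\ne x}V(x-y)-\mu\,\delta_{zz'}N_z .
\]
These are even self-adjoint operators, localized in $D_z$ and $D_z\cup D_{z'}$ respectively. For bounded $I$ let $Z(I)=\{z:{\rm dist}(z,I)\le r_0+1\}$. The \emph{local Hamiltonian} is
\[
H(I)=\sum_{z\in Z(I)}T_z+\sum_{z\text{ or }z'\in Z(I)}U_{zz'} .
\]
It will be applied term by term, and only to vectors on which the sum converges absolutely.

We need a dense supply of operators that preserve temperedness. A wave function of $n\ge0$ particles in an open set $B$ is \emph{regular} if it belongs to $C_c^\infty(B^n)$ and, in the singular case, vanishes near the planes $x_i=x_j$. Let $B$ be a ball and $B'$ the concentric ball with radius larger by one. Let $0\le g\le1$ be smooth, zero near $\bar B$, and such that $1-g$ has compact support in $B'$. A \emph{test operator} is a finite sum
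\[
X=\sum_j|\phi_j\ra\la\phi_j'|\otimes\Gamma(g)\quad\text{on }\Fo_B\otimes\Fo_{B^c},
\]
where $\phi_j,\phi_j'$ are regular and $\Gamma(g)$ multiplies by $\prod_yg(y)$. It belongs to $\Al_{B'}$. If $X$ is homogeneous, then
\begin{equation}\label{eq:TEST}
a(x)X=\pm\, g(x)Xa(x)+X^\flat(x),\qquad
X^\flat(x)=\sum_j|a(x)\phi_j\ra\la\phi_j'|\otimes\Gamma(g).
\end{equation}
The sign is $+$ for even $X$. The function $X^\flat$ is norm-smooth and has compact support in $B$.

\begin{lem}\label{lem:TEMP}
Let $\psi$ be tempered and $M=1+\tilde N_z+N_{z'}+r(x,\gamma)^{-1}$.
\begin{itemize}
\item[(a)] Each $M^k\partial^\alpha a(\cdot)\psi$ is bounded in $L^2(D_z)$, uniformly in $z,z'$.
\item[(b)] $\|T_z^k\psi\|\le C_k$ and $\|U_{zz'}^k\psi\|\le C_k\la z-z'\ra^{-k\sigma}$.
\item[(c)] $X\psi$ is tempered for every test operator $X$.
\item[(d)] A family of states with common bounds in (\ref{eq:TEMP}) is norm precompact on each $\Al_I$. For any family with this precompactness, any local $A$ and any $\delta>0$, some test operator $X$ satisfies $\omega(|A-X|^2)\le\delta$ throughout the family.
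\end{itemize}
Each bound uses (\ref{eq:TEMP}) for only finitely many $k$, and uses its last term only near the region concerned.
\end{lem}

\begin{proof}
(a) For $\alpha=0$ use (\ref{eq:CAMP}) and H\"older's inequality. We have $|\nabla_xM|\le M^2$. One integration by parts, done first with $\min(M,n)$ in place of $M$, gives for a smooth cutoff $\chi$ supported in a ball $D$
\begin{equation}\label{eq:INT}
\|\chi M^k\partial_ju\|^2\le C\,\|M^{2k+1}u\|_{L^2(D)}\,\|u\|_{H^2(D)} .
\end{equation}
Now use induction on $|\alpha|$.

(b) For $n$ nonnegative numbers, $(\sum s_i)^k\le n^{k-1}\sum s_i^k\le n^{2k-1}+\sum s_i^{2k}$. Thus $T_z^k\le N(D_z)^{2k-1}+d\Gamma(t_z^{2k})$, where $N(D)$ counts the particles in $D$. The last operator has expectation $\|t_z^ka(\cdot)\psi\|^2$, which is controlled by (\ref{eq:TEMP}). The same numerical inequality applies to
\[
|U_{zz'}|\le C\la z-z'\ra^{-\sigma}(1+N_{z'})\sum_{x\in\gamma\cap Q_z}r(x,\gamma\setminus x)^{-m},
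\]
which holds for some $m$ by V2 and V3.

(c) The operator $X$ changes the configuration only in $B$, and by a bounded number of particles. The particles it creates are at a fixed positive distance from the exterior ones and, in the singular case, from each other. This controls the first two terms of (\ref{eq:TEMP}). The third is controlled by (\ref{eq:TEST}).

(d) Let $\Delta^{\rm N}$ be the Neumann Laplacian of a ball. Then $d\Gamma(1-\Delta^{\rm N})$ has compact resolvent and uniformly bounded expectation, which gives precompactness. By Kaplansky's theorem, $A\in\Al_B$ is the strong limit of a bounded sequence of sums $\sum_j|\phi_j\ra\la\phi_j'|\otimes1$. Also $\Gamma(g)\to1$ strongly on $\Fo_{B^c}$ as $g\uparrow1$ outside $\bar B$. Both limits are uniform on precompact sets of normal states.
\end{proof}

We shall use four known facts.

\medskip\noindent
\emph{Localization} (see \cite{Le}). Let $0\le g\le1$ equal $1$ outside a bounded set $I$. Let $e$ run through an orthonormal basis of $\Fo_I$ with definite particle numbers, and put
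\[
X_e=\Gamma(g)\,a\bigl(\Gamma(\sqrt{1-g^2})\,e\bigr),
\]
where $a(\phi)$ annihilates the many-particle wave function $\phi$. These are homogeneous elements of $\Al_I$, and
\begin{equation}\label{eq:LOSS}
\sum_eX_e^*X_e=1,\qquad a(x)X_e=\pm\,g(x)X_ea(x).
\end{equation}
On position distributions, the operation $\omega\mapsto\sum_e\omega(X_e^*\cdot X_e)$ keeps each particle independently with probability $g(x)^2$.

\medskip\noindent
\emph{Lieb--Robinson bound} \cite{LiR,NSY}. Let $K=\sum_jk_j$ be a finite sum of even self-adjoint $k_j\in\Al_{I_j}$. Suppose $\sum_{j:I_j\cap J\ne\emptyset}\|k_j\|\le v$ for $J=I$ and for each $J=I_i$. Then for $A\in\Al_I$ and even $A'\in\Al_{I'}$,
\begin{equation}\label{eq:LR}
\|[e^{itK}Ae^{-itK},A']\|\le2\|A\|\|A'\|\sum_{n\ge n_0}\frac{(2v|t|)^n}{n!},
\end{equation}
where $n_0$ is the least length of a chain of overlapping $I_j$ joining $I$ to $I'$.

\medskip\noindent
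\emph{Ultraproducts} (\S 3.1 and Theorem 4.1 of \cite{AH}). Let $\varphi_n$ be faithful normal states of von Neumann algebras $\vN_n$, and take limits along a free ultrafilter. Let $\mathcal I$ consist of the bounded sequences with $\varphi_n(y_n^*y_n+y_ny_n^*)\to0$. The bounded sequences $x$ with $x\mathcal I+\mathcal Ix\subset\mathcal I$ form, modulo $\mathcal I$, a von Neumann algebra. The state $\lim\varphi_n$ on it is faithful and normal, and its modular group acts termwise by the modular groups of the $\varphi_n$.

\medskip\noindent
\emph{Monotonicity} \cite{Pe}. Let $\Omega$ be a cyclic and separating unit vector for $\vN$, with modular operator $\mathit\Delta$. Let $\rho$ be its density matrix on a type I subfactor. For $X$ in that subfactor and $0\le s\le1$,
\begin{equation}\label{eq:MONO}
\la X\Omega,\mathit\Delta^sX\Omega\ra\le\Tr(X^*\rho^sX\rho^{1-s}).
\end{equation}

\section{Equilibrium conditions appropriate for continuous systems}

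On a lattice the generator of the dynamics acts on $\Al_I$ as $i[H(I),\,\cdot\,]$. We require the same in a weak form. This corresponds to the Gibbs condition used in \cite{AM1,M}.

\begin{df}\label{df:KMS}
Let $\omega$ be tempered. Let $\vN$ be a von Neumann algebra that contains a representation of $\Al$ and has a cyclic and separating vector $\Omega$ inducing $\omega$. Write its modular operator as $e^{-\beta\Li}$, and put $\alpha_t={\rm Ad}\,e^{it\Li}$. We call $(\vN,\Omega)$ a \emph{thermal extension} of $\omega$ if the Heisenberg equation
\begin{equation}\label{eq:H}
\frac d{dt}\la Y\Omega,\alpha_t(A)\Omega\ra\Big|_{t=0}
=i\la YH(I)\Omega,A\Omega\ra-i\la Y\Omega,AH(I)\Omega\ra
\end{equation}
holds for all bounded $I$, all $A\in\Al_I$ and all $Y\in\vN'$. We call $\omega$ a \emph{KMS state} if $\vM_\omega=\pi_\omega(\Al)''$, with the GNS vector, is a thermal extension.
\end{df}

Thus a KMS state is a tempered state that satisfies the usual $\beta$-KMS condition for an automorphism group of $\vM_\omega$ solving (\ref{eq:H}). Enlarging $I$ does not change the right side of (\ref{eq:H}), so it suffices to consider balls. The derivative at time $t$ is given by the same formula with $Y_t=e^{-it\Li}Ye^{it\Li}\in\vN'$ in place of $Y$, and it is continuous in $t$.

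If $J$ is a finite union of cells, comparison with the free gas with Neumann conditions on each cell gives
\begin{equation}\label{eq:ENT}
S_J(\omega)\le\|a(\cdot)\Omega\|^2_{H^1(J)}+C|J| .
\end{equation}
The next condition is a version of the local thermal stability of \cite{AS}, in which the competing states are produced by local operations.

\begin{df}
A tempered state $\omega$ is \emph{locally stable} if
\begin{equation}\label{eq:LS}
S_J(\omega')-S_J(\omega)\le\beta\bigl(\omega'(H(I))-\omega(H(I))\bigr)
\end{equation}
whenever $I\subset J$ are finite unions of cells, $X_1,X_2,\dots\in\Al_I$ are homogeneous with $\sum X_i^*X_i=1$, and $\omega'=\sum\omega(X_i^*\cdot X_i)$ is tempered.
\end{df}

An invariant state has \emph{finite energy} if $a(\cdot)\Omega\in H^1_{\rm loc}$ and both $N_0^2$ and $\sum_{x\in\gamma\cap Q_0}\sum_{y\in\gamma\setminus x}|V(x-y)|$ have finite expectation. Let $\Lambda_n$ be an open cube made of $n^\nu$ cells. The mean energy and mean free energy are
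\[
e(\omega)=\omega(T_0)+\sum_z\omega(U_{0z}),\qquad
f(\omega)=e(\omega)-\beta^{-1}\lim_nn^{-\nu}S_{\Lambda_n}(\omega).
\]
The limit exists by (\ref{eq:ENT}) and the subadditivity of entropy for even states.

\begin{thm}\label{thm:EQ}
Assume V1--V3. For an invariant state $\omega$ of the Fermi or Bose gas the following are equivalent.
\begin{itemize}
\item[(i)] $\omega$ has finite energy and minimizes $f$ among invariant states of finite energy.
\item[(ii)] $\omega$ is a KMS state.
\item[(iii)] $\omega$ is locally stable.
\end{itemize}
Such states exist, and $\min f=-\lim_n(\beta n^\nu)^{-1}\log\Tr e^{-\beta H_{\Lambda_n}}$.
\end{thm}

Temperedness is not assumed in (i); it is part of the conclusion. The next two theorems do not assume invariance. We write $\Lambda\to\R^\nu$ when $\Lambda$ eventually contains every ball.

\begin{thm}\label{thm:DYN}
There are even self-adjoint $K_R\in\Al_{B(R)}$, independent of $\beta$ and of the state, such that in every KMS state
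\[
\alpha_t(A)=\mathop{\text{\rm s-lim}}_{R\to\infty}e^{itK_R}Ae^{-itK_R}\qquad(A\in\Al,\ t\in\R).
\]
Every sequence of Gibbs states of $H_\Lambda$ with $\Lambda\to\R^\nu$ has a subsequence converging to a KMS state. Along it, all multi-time correlation functions of local operators converge to those of $\alpha$.
\end{thm}

\begin{thm}\label{thm:EVEN}
Every KMS state $\omega$ of the Fermi gas is even, and the center of $\vM_\omega$ has no nonzero odd element. For each bounded $I$, this center equals the center of $\pi_\omega(\Al_{I^c})''$.
\end{thm}

\section{On the local regularity of Gibbs states}

To reach all minimizers of $f$ we must allow small perturbations of the Hamiltonian. Let $P$ be an even self-adjoint test operator, not necessarily gauge invariant, with lattice translates $P_z$. Put
\[
P_\Lambda=\sum_{z+B'\subset\Lambda}P_z,\qquad
H'=H_\Lambda+\eps P_\Lambda,\qquad
\rho=e^{-\beta H'}/\Tr e^{-\beta H'} .
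\]
The \emph{Gibbs system} is $B(\Fo_\Lambda)$ acting on the Hilbert--Schmidt operators, with $\Omega=\rho^{1/2}$ and $\Li=[H',\,\cdot\,]$. We regard $\rho$ as a state of $\Al$ with no particles outside $\Lambda$.

\begin{pro}\label{pro:REG}
There are constants $C_k^*$, independent of $P$ and $\Lambda$, with the following property. If $0\le\eps\le\eps_0(P,k)$, where $\eps_0(P,k)>0$, then the first two terms of (\ref{eq:TEMP}) for $\Omega$ are at most $C_k^*$ for all $z$. The whole of (\ref{eq:TEMP}) is at most $C_k^*$ when $z+B(r_0+1)\subset\Lambda$.
\end{pro}

\begin{proof}
Put $\xi(x)=a(x)\Omega$, and let $\E$ denote the expectation of functions of $\gamma$. Constants depending on $P$ are written $C_P$. They always occur multiplied by $\eps$, and for each $k$ only finitely many occur. We choose $\eps_0$ so that all these products are at most one.

\medskip\noindent
\emph{Step 1: a balance inequality.}
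Let $G(x,\gamma)$ be real, bounded and Lipschitz, uniformly in the particle number, and let it vanish for $x$ outside a ball $D$. Write $\nabla G$ for its gradient in all positions, and put
\[
b(G)=\E\Bigl[(N(D)+1)\int G(x,\gamma)^2dx\Bigr].
\]
The Fourier transform of $G\xi$ is $A_p\Omega$, where $A_p=(2\pi)^{-\nu/2}\int e^{-ipx}G(x,\gamma)a(x)\,dx$. Expansion in eigenvectors of $H'$ gives the equality in
\begin{equation}\label{eq:DB}
\|e^{-\beta\Li/2}A_p\Omega\|^2=\Tr(\rho A_pA_p^*)\le Cb(G).
\end{equation}
For the inequality, note that $A_p^*\Psi$ is a sum over the choice of the inserted particle. Only particles in $D$ contribute, and the Schwarz inequality for this sum gives the factor $N(D)+1$.

On $n+1$ particles the form $\mathfrak q$ of $H_\Lambda$ is defined also on unsymmetrized functions, and it commutes with permutations. For $\Psi\in D(H_\Lambda)$ the IMS formula therefore gives
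\begin{equation}\label{eq:IMS}
\mathfrak q(G\Psi)={\rm Re}\la G\Psi,GH_\Lambda\Psi\ra+\bigl\||\nabla G|\Psi\bigr\|^2 .
\end{equation}
Split $\mathfrak q$ into the kinetic energy of the particle $x$, the term $\Phi$, and the form of the other $n$ particles. Apply (\ref{eq:IMS}) to the components of the eigenvectors of $H'$, multiply by $n+1$, and sum with the Gibbs weights. The sums converge because $\Tr\rho H_\Lambda^2<\infty$ and $H_\Lambda\ge c_\Lambda N^2-CN$. We obtain
\[
\|\nabla_x(G\xi)\|^2+\la G\xi,(\Phi+\Li)G\xi\ra
=\bigl\||\nabla G|\xi\bigr\|^2-\eps\,{\rm Re}\la G\xi,[Ga,P_\Lambda]\Omega\ra ,
\]
where norms and inner products include the integral over $x$. Now use $s\ge-\beta^{-1}e^{-\beta s}$ with $s=p^2+\Li+\lambda$, together with (\ref{eq:DB}). For each $\lambda\in\R$ this gives
\begin{equation}\label{eq:BAL}
\la G\xi,(\Phi-\lambda)G\xi\ra
\le\bigl\||\nabla G|\xi\bigr\|^2+Ce^{-\beta\lambda}b(G)
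+\eps\|G\xi\|\,\|[Ga,P_\Lambda]\Omega\| .
\end{equation}

\medskip\noindent
\emph{Step 2: particle numbers.}
Fix $z_0\in\Z^\nu$. Let $w(x)=(1+\eta|x-z_0|)^{-\sigma}$ and $N_w=\sum_{x\in\gamma}w(x)$. By Appendix \ref{app:SS} we can fix $\eta>0$ so small that
\begin{equation}\label{eq:SS}
\sum_{x\in\gamma}w(x)\Phi(x,\gamma\setminus x)\ge cN_w^2-CN_w,\qquad c>0 .
\end{equation}
Put $F(\gamma)=\min(1+N_w,n)^k$. Apply (\ref{eq:BAL}) with $\lambda=0$ to
\[
G_z(x,\gamma)=\chi_z(x)w(x)^{1/2}F(\gamma\cup x)
\]
and sum over $z$. Since $|\nabla w|\le Cw$, we have $\sum_z|\nabla G_z|^2\le C_kw(x)F(\gamma\cup x)^2$. Also $F(\gamma\cup x)\le2^kF(\gamma)$. Hence the first two terms on the right of (\ref{eq:BAL}) sum to at most $C_k\E[(1+N_w)F^2]$.

For the last term write
\[
[a(x)F,P_\Lambda]=[a(x),P_\Lambda]F+a(x)[F,P_\Lambda].
\]
By (\ref{eq:TEST}), $\|[a(x),P_\Lambda]\psi\|\le C_P(\|a(x)\psi\|+\|\psi\|)$. For a fixed configuration outside $z+B$, the operator $P_z$ has a square integrable kernel, and it changes $N_w$ by at most $C_Pw(z)$. Hence
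\[
\|N_w^{1/2}[F,P_z]\Omega\|\le C_Pw(z)\,\|(1+N_w)^{1/2}F\Omega\| .
\]
As $w$ is summable, the last terms of (\ref{eq:BAL}) sum to at most $\eps C_P\E[(1+N_w)F^2]$.

Together with (\ref{eq:CAMP}) and (\ref{eq:SS}) this gives $\E[N_w^2F^2]\le C_k\E[(1+N_w)F^2]$. Separating the event $N_w^2\le C_k(1+N_w)+1$, on which $F$ is bounded independently of $n$, we get $\E F^2\le C_k'$. Let $n\to\infty$. This bounds the moments of $N_{z_0}$ and of $\tilde N_{z_0}$.

\medskip\noindent
\emph{Step 3: close pairs in the singular case.}
Let $\pi(\delta)$ be the supremum over $z$ of the expected number of $x\in\gamma\cap Q_z$ with $r(x,\gamma\setminus x)\le\delta$. It is bounded by Step 2. For $\delta<1/4$ put
\[
G^\delta=\min\{1,(2-r/\delta)_+\},\qquad G=\chi(x)G^\delta ,
\]
where $\chi\in C_c^\infty(D_z)$ equals one on $Q_z$. On the support of $G$ we have $\Phi\ge m(\delta)\delta^{-2}-C(1+\tilde N_z)$, and $m(\delta)\to\infty$ as $\delta\to0$ by V3. Moreover
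\[
\|G\xi\|^2\le C\pi(2\delta),\qquad
\bigl\||\nabla G|\xi\bigr\|^2\le C\delta^{-2}\pi(2\delta),\qquad b(G)\le C .
\]
Separating the event $\tilde N_z>\delta^{-2}$ and using Step 2 gives
\[
\la G\xi,(1+\tilde N_z)G\xi\ra\le C\delta^{-2}\pi(2\delta)+C_k\delta^k .
\]

At most $C_P$ of the $P_{z'}$ fail to commute with $Ga$. For $\delta$ below a threshold depending on $P$, they neither create nor remove a member of a pair at distance at most $2\delta$. They then commute with $\sum_{x\in\gamma}G(x,\gamma\setminus x)^2$, so $\|[Ga,P_\Lambda]\Omega\|\le C_P\|G\xi\|$ by (\ref{eq:CAMP}). Above the threshold this norm is at most $C_P$ by Step 2, and hence at most $C_P\delta^k$ with a larger constant.

Thus (\ref{eq:BAL}) with $\lambda=\delta^{-2}$ yields, for small $\delta$,
\[
\pi(\delta)\le Cm(\delta)^{-1}\pi(2\delta)+C_k\delta^k .
\]
The coefficient of $\pi(2\delta)$ is eventually below $2^{-k-1}$. Iteration gives $\pi(\delta)\le C_k'\delta^k$. As $k$ is arbitrary, the second term of (\ref{eq:TEMP}) is bounded.

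\medskip\noindent
\emph{Step 4: derivatives.}
We work in balls about $z$ with radii decreasing from $r_0+1$ towards $r_0$. There each $|\partial_x^\alpha\Phi|$ is bounded by a constant times a power of the weight $M$ of Lemma \ref{lem:TEMP}. Steps 2 and 3 bound the $L^2$-norms of $M^k\xi$. The matrix elements of $\xi$ between eigenvectors of $H'$ satisfy, as distributions in $\Lambda$,
\begin{equation}\label{eq:FIELD}
(-\Delta_x+\Li)\xi=-\Phi\xi-\eps[a(x),P_\Lambda]\Omega .
\end{equation}
This follows from $a(x)H_\Lambda=(H_\Lambda-\Delta_x+\Phi)a(x)$; for the singular case see Appendix \ref{app:COLL}. For a smooth cutoff $\chi$ we get $(-\Delta+\Li)(\chi\xi)=\zeta$, where
\[
\zeta=-\chi\Phi\xi-\eps\chi[a,P_\Lambda]\Omega-2\nabla\cdot(\xi\nabla\chi)+\xi\Delta\chi .
\]
Take Fourier transforms. On the spectral subspace $\Li\ge-p^2/2$ invert $p^2+\Li$. On its complement use (\ref{eq:DB}) with $G=\chi$. This gives
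\[
\|\widehat{\chi\xi}(p)\|\le2|p|^{-2}\|\hat\zeta(p)\|+Ce^{-\beta p^2/4},
\]
and therefore $\|\chi\xi\|_{H^{j+2}}\le C(1+\|\zeta\|_{H^j})$ for $j\ge-1$.

The case $j=-1$ bounds $\xi$ in $H^1$. Suppose $\xi$ is bounded in $H^{j+1}$, with $j\ge0$. By (\ref{eq:INT}), $M^k\partial^\alpha\xi$ is bounded in $L^2$ for $|\alpha|\le j$ on a smaller ball. So $\Phi\xi$ is bounded in $H^j$ by the Leibniz rule. By (\ref{eq:TEST}), the $H^j$-norm of $[a,P_\Lambda]\Omega$ is at most $C_P$. Hence $\zeta$ is bounded in $H^j$, and $\xi$ in $H^{j+2}$ on a still smaller ball. Induction completes the proof.
\end{proof}

\begin{lem}\label{lem:FINH}
Let $I$ be a ball, $\eps$ small and $\Lambda$ large. Then the Gibbs system satisfies (\ref{eq:H}) with $H(I)+\eps P(I)$ in place of $H(I)$. Here $P(I)$ is the sum of the $P_z$ for which $z+B'$ meets $I$.
\end{lem}

\begin{proof}
By Proposition \ref{pro:REG} and Lemma \ref{lem:TEMP}(b), $H(I)$ is defined on $\Omega$, and so on all eigenvectors $\Psi,\Psi'$ of $H'$. We claim that for $A\in\Al_I$
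\[
\la(H_\Lambda-H(I))\Psi',A\Psi\ra=\la A^*\Psi',(H_\Lambda-H(I))\Psi\ra .
\]
Both sides are weakly continuous in $A$. So it suffices to prove the identity for test operators built on the ball $I$, one particle number at a time. Such an operator and its adjoint preserve the form domain. The form of $H_\Lambda-H(I)$ involves only particles outside $I$. Its kinetic weight $\sum_{z\notin Z(I)}\chi_z^2$ vanishes wherever $\nabla g\ne0$. Hence the form commutes with the test operator, which proves the claim.

Put $h=(H(I)+\eps P(I))\rho^{1/2}$. Comparing matrix elements, we obtain the identity of trace class operators
\[
\rho^{1/2}(\alpha_t(A)-A)\rho^{1/2}
=i\int_0^te^{isH'}\bigl(h^*A\rho^{1/2}-\rho^{1/2}Ah\bigr)e^{-isH'}ds .
\]
This is (\ref{eq:H}), since the commutant consists of the right multiplications.
\end{proof}

\section{On the time evolution of temperature states}

We first define $K_R$. Since $\sigma>2\nu-1$, we can fix $0<\vartheta<1/2$ with
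\[
\kappa:=(1-2\vartheta)(\sigma+1-\nu)-\nu>0 .
\]
Put $\ell=R^{1-2\vartheta}$. Let $0\le\theta\le1$ be radial, equal to one on $B(1)$, and in $C_c^\infty(B(2))$. Write $\theta_R=\theta(\cdot/R)$. Let $U^<_{zz'}$ be $U_{zz'}$ with $V$ replaced by $\theta_\ell V$. It also obeys Lemma \ref{lem:TEMP}(b).

A \emph{term} $h$ is either a $T_z$, with region $D_z$ and weight $c_h=1$, or a nonzero $U^<_{zz'}$, with region $D_z\cup D_{z'}$ and weight $c_h=\la z-z'\ra^{-\sigma}$. Set
\[
\tilde h=h\,\mathbf 1(|h|\le c_hR^\vartheta),\qquad
K_R=\sum\{\tilde h:\text{the region of $h$ lies in }B(R)\},
\]
and $A_R(t)=e^{itK_R}Ae^{-itK_R}$.

\begin{pro}\label{pro:DYN}
Let $(\vN,\Omega)$ be a thermal extension of a tempered state $\omega$. For bounded $I$ and $T>0$ there is $C$ such that, for large $R$,
\begin{equation}\label{eq:LOC}
|\la Y\Omega,(\alpha_t(A)-A_R(t))\Omega\ra|\le CR^{-\kappa}\|A\|\|Y\|
\qquad(A\in\Al_I,\ Y\in\vN',\ |t|\le T).
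\end{equation}
Consequently $A_R(t)\to\alpha_t(A)$ strongly for all $A\in\Al$, and $\omega$ is a KMS state.
\end{pro}

\begin{proof}
Let $\|A\|=\|Y\|=1$. Take $R'\ge2R$ and put $J=B(2R')$. All constants below are independent of $R'$. The long-range energy near $B(R)$ is $W=\sum_{\{x,y\}\subset\gamma}u(x,y)$, where
\[
u(x,y)=\bigl((1-\theta_\ell)V\bigr)(x-y)\,
\bigl[1-(1-\theta_R(x))(1-\theta_R(y))\bigr]\,\theta_{R'}(x)\theta_{R'}(y).
\]
The function $u$ vanishes unless $|x-y|\ge\ell$ and one of the points lies in $B(2R)$. Its derivatives of positive order are $O(\ell^{-1}|x-y|^{-\sigma})$.

Put $\psi_s=e^{isW}\Omega$. Since
\[
a(x)\psi_s=e^{isW}e^{is\sum_{y\in\gamma}u(x,y)}a(x)\Omega ,
\]
Lemma \ref{lem:TEMP}(a) shows that $\psi_s$ is tempered, uniformly in $R$, $R'$ and $|s|\le T$.

The vector $W\Omega$ need not be small, but $W$ is almost conserved. Indeed $\sum_{z\in Z(J)}\chi_z^2=1$ on $J$, so
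\[
[H(J),e^{isW}]\Omega
=e^{isW}\sum_j\bigl(-2is\,\nabla_jW\cdot\nabla_j-is\,\Delta_jW+s^2|\nabla_jW|^2\bigr)\Omega ,
\]
where $j$ runs over the particles. Let $d_{zz'}$ be the supremum of the first and second derivatives of $u$ on $Q_z\times Q_{z'}$. Then
\[
\sum_{z,z'}d_{zz'}\le CR^\nu\ell^{\nu-\sigma-1}=CR^{-\kappa}.
\]
By the Schwarz inequality, the cells $z,z'$ contribute to the first term a vector of norm at most
\[
Cd_{zz'}\|(1+N_z+N_{z'})^2\nabla a(\cdot)\Omega\|_{L^2(Q_z)}\le Cd_{zz'} .
\]
The other two terms are multiplications, bounded by constant multiples of $\sum d_{zz'}N_zN_{z'}$ and of its square. Hence
\begin{equation}\label{eq:CONS}
\|[H(J),e^{isW}]\Omega\|\le CR^{-\kappa}.
\end{equation}

Let $X_s=A_R(t-s)$ and
\[
\Xi(s)=\la Y\Omega,\alpha_s(e^{-isW}X_se^{isW})\Omega\ra=\la Y_s\psi_s,X_s\psi_s\ra .
\]
The operator to which $\alpha_s$ is applied lies in $\Al_J$. The partial derivatives in the several occurrences of $s$ exist, by (\ref{eq:H}) for that in $\alpha_s$, and they are jointly continuous. Thus
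\begin{equation}\label{eq:DUH}
\Xi'(s)=i\la Y_s\zeta_s,X_s\psi_s\ra-i\la Y_s\psi_s,X_s\zeta_s\ra ,
\end{equation}
where
\[
\zeta_s=(H(J)-W-K_R)\psi_s-[H(J),e^{isW}]\Omega .
\]
The commutator is controlled by (\ref{eq:CONS}). We divide $H(J)-W-K_R$ into four parts.

1. The terms whose regions miss $B(R)$, and the long-range pair energies with the factor $(1-\theta_R(x))(1-\theta_R(y))$. These are even and localized outside $B(R)$. They commute with $X_s$ and $Y_s$, and so cancel in (\ref{eq:DUH}).

2. The remaining long-range pair energies. They involve one point in $B(2R)$ and one outside $B(R')$. Their sum, applied to $\psi_s$, tends to zero as $R'\to\infty$, uniformly in $s$.

3. The differences $h-\tilde h$ for the terms whose regions meet $B(R)$. These have total weight at most $CR^\nu$. For every $k$, Lemma \ref{lem:TEMP}(b) gives
\[
\|(h-\tilde h)\psi_s\|\le(c_hR^\vartheta)^{-k}\|h^{k+1}\psi_s\|\le C_kc_hR^{-k\vartheta}.
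\]

4. The $\tilde h$ whose regions meet both $B(R)$ and its complement. They contribute at most $\sum\|[\tilde h,X_s]\|$. For large $R$ all regions have diameter at most $3\ell$. So (\ref{eq:LR}) applies with $v=CR^\vartheta$ and $n_0\ge R/(4\ell)=R^{2\vartheta}/4$. The contribution is at most $CR^{\nu+\vartheta}2^{-n_0}$.

Parts 3 and 4 decrease faster than any power of $R$. Hence $|\Xi(t)-\Xi(0)|\le CR^{-\kappa}$ once $R'$ is large enough.

We have $\Xi(0)=\la Y\Omega,A_R(t)\Omega\ra$. In $\Xi(t)$ we may replace $W$ by the sum $W_I$ over the pairs with a point in $I$, because $W-W_I$ commutes with $A$ and with $W_I$. Since $\|W_I\Omega\|\le C\ell^{\nu-\sigma}\le CR^{-\kappa}$, the estimate (\ref{eq:LOC}) follows.

As $\vN'\Omega$ is dense, (\ref{eq:LOC}) gives $A_R(t)\to\alpha_t(A)$ weakly. For a local unitary $A$ the limit is unitary, so the convergence is strong. It extends to $\Al$ by linearity and continuity. Thus $\alpha$ leaves the weak closure $\vM$ of $\Al$ invariant. The modular operator and conjugation of $\vN$ then restrict to those of $\vM$ on $\overline{\vM\Omega}$. In particular, every element of the commutant of $\vM$ on that subspace extends to an element of $\vN'$. So (\ref{eq:H}) holds for $\vM_\omega$.
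\end{proof}

\begin{lem}\label{lem:CONT}
Let $(\vN,\Omega)$ be a thermal extension.
\begin{itemize}
\item[(a)] If $X\in\Al_I$ and $X\Omega$ is tempered, then $X\Omega\in D(\Li)$ and $\Li X\Omega=[H(I),X]\Omega$.
\item[(b)] For local $A$ and $\delta>0$ there are $C$ and $A'\in\vN'$ with
\[
\|(\alpha_t(A)-A)\Omega\|\le\delta+C|t|,\qquad
\|(A-A')\Omega\|\le\delta,\qquad\|A'\|\le C .
\]
The constant $C$ depends on the state only through the bounds in (\ref{eq:TEMP}), and it serves for all lattice translates of $A$.
\end{itemize}
For fixed $A$ and $P$, statement (b) also holds for Gibbs systems, uniformly for small $\eps$ and large $\Lambda$.
\end{lem}

\begin{proof}
(a) In (\ref{eq:H}) we may move $H(I)$ onto $X\Omega$ term by term. Since $\vN'\Omega$ is dense, we get $(e^{it\Li}-1)X\Omega=i\int_0^te^{is\Li}[H(I),X]\Omega\,ds$.

(b) By Lemma \ref{lem:TEMP}(d), choose a test operator $X$ with $\|(A-X)\Omega\|\le\delta/2$. By (a) and Lemma \ref{lem:TEMP}(b),(c), we have $\|\Li X\Omega\|\le C$. This gives the first bound.

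Let $X_\tau$ be the average of $\alpha_t(X)$ against the centered Gaussian of variance $\tau^2$. Then $\|(X-X_\tau)\Omega\|\le C\tau$. With the modular conjugation $\mathsf J$, put $A'=\mathsf J\alpha_{i\beta/2}(X_\tau^*)\mathsf J$. It satisfies $A'\Omega=X_\tau\Omega$ and $\|A'\|\le e^{\beta^2/(8\tau^2)}\|X\|$. Take $\tau$ small. For Gibbs systems use Proposition \ref{pro:REG} and Lemma \ref{lem:FINH} in the same way.
\end{proof}

Let $\KK$ be the set of KMS states for which (\ref{eq:TEMP}) is at most $C_k^*$ for all $k$ and $z$.

\begin{pro}\label{pro:COMP}
The KMS states form a convex set. The set $\KK$ is convex and weak$^*$ compact, and it contains an invariant state. For fixed $P$, every sequence of Gibbs states with $\Lambda\to\R^\nu$ and $\eps\to0$ has a subsequence converging to an element of $\KK$.
\end{pro}

\begin{proof}
A weighted direct sum of thermal extensions is a thermal extension of the mixture. Convexity therefore follows from Proposition \ref{pro:DYN}.

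Let $(\vN_n,\Omega_n)$ be either Gibbs systems as in the statement, or the GNS systems of a sequence in $\KK$. By Lemma \ref{lem:TEMP}(d) we may assume that the states converge in norm on each $\Al_I$. The limit $\omega$ obeys the bounds $C_k^*$ by lower semicontinuity. We show that the ultraproduct $(\vN,\Omega)$, in its GNS representation, is a thermal extension of $\omega$.

If $(y_n)\in\mathcal I$ and $A$ is local, Lemma \ref{lem:CONT}(b) gives
\[
\|y_nA\Omega_n\|\le\delta\|y_n\|+C\|y_n\Omega_n\| .
\]
The same holds for $y_n^*A^*$. So the constant sequence $A$ multiplies $\mathcal I$ into itself on both sides. This represents $\Al$ in $\vN$, with $\Omega$ inducing $\omega$. The representation is locally normal because $\omega$ is and $\Omega$ is separating.

For $x,y\in\vN$ put $(y,x)=\la\mathsf Jy^*\mathsf J\Omega,x\Omega\ra$, and likewise in $\vN_n$. Let $A$ be local and $y=(y_n)$. The function $(y_n,\alpha_t(A))$ is the value at $t+i\beta/2$ of a uniformly bounded analytic function on the strip $0<{\rm Im}\,t<\beta$. Its boundary values are the expectations of $y_n^*\alpha_t(A)$ and of $\alpha_t(A)y_n^*$. These converge along the ultrafilter to the corresponding functions of $\vN$, locally uniformly in $t$ by Lemma \ref{lem:CONT}(b). By the Poisson formula, $(y_n,\alpha_t(A))\to(y,\alpha_t(A))$ locally uniformly.

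Let $h_m$ be obtained from $H(I)$ by keeping the summands with $|z|,|z'|\le m$ and cutting off the spectrum of each at $\pm m$. By Lemma \ref{lem:TEMP}(b),
\[
\eta_m:=\limsup_n\|(H(I)-h_m)\Omega_n\|\longrightarrow0 ,
\]
and $h_m\Omega\to H(I)\Omega$. Integrate (\ref{eq:H}) in $\vN_n$ and take the limit. The term $\eps P(I)$ disappears, and for $A\in\Al_I$ we obtain
\[
\Bigl|(y,\alpha_t(A)-A)-i\int_0^t(y,\alpha_s([h_m,A]))\,ds\Bigr|
\le2|t|\,\|A\|\,\eta_m\sup_n\|y_n\| .
\]
Letting $m\to\infty$ gives (\ref{eq:H}) for $\vN$. By Proposition \ref{pro:DYN}, $\omega\in\KK$.

This proves the last assertion. It also shows that $\KK$ is nonempty and compact in the metrizable topology of local norm convergence, and hence weak$^*$ compact. Lattice translations preserve $\KK$, so they have a fixed point by the Markov--Kakutani theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:DYN}]
Only the statement on correlation functions remains. Take $\eps=0$ in the preceding proof. The modular group of the ultraproduct acts termwise, so a finite-volume correlation function tends along the ultrafilter to
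\[
\la\Omega,\alpha_{t_1}(A_1)\cdots\alpha_{t_j}(A_j)\Omega\ra .
\]
By Proposition \ref{pro:DYN}, this number can be computed in $\vM_\omega$ from the modular group of $\omega$. It is thus independent of the ultrafilter, and the ordinary limit exists.
\end{proof}

\section{Equivalence of the KMS condition and the variational principle}

For a density matrix $\rho$ on $\Fo_{\Lambda_n}$ of finite energy, put
\[
F_n(\rho)=\Tr\rho H_{\Lambda_n}-\beta^{-1}S(\rho).
\]
Its minimum is $F_n^0=-\beta^{-1}\log\Tr e^{-\beta H_{\Lambda_n}}$.

\begin{pro}\label{pro:LS}
Every KMS state is locally stable.
\end{pro}

\begin{proof}
Let $X_i$, $I$, $J$ and $\omega'$ be as in (\ref{eq:LS}). Each $X_i\Omega$ is tempered because $\omega'$ is. By Lemma \ref{lem:CONT}(a),
\[
\sum_i\la X_i\Omega,\Li X_i\Omega\ra=\omega'(H(I))-\omega(H(I)).
\]
Let $\rho,\rho'$ be the density matrices of $\omega,\omega'$ on $\Fo_J$. The first is faithful, since $\Omega$ is separating. Let $p_a$ be its eigenvalues. Subtract both sides of (\ref{eq:MONO}) from $\|X_i\Omega\|^2$, divide by $s$, and let $s\downarrow0$. Monotone convergence gives
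\[
\beta\la X_i\Omega,\Li X_i\Omega\ra\ge\sum_{a,b}p_a\,|(X_i)_{ba}|^2(\log p_a-\log p_b).
\]
By (\ref{eq:ENT}), $S(\rho)$ is finite. The sum of the right side over $i$ is therefore $-S(\rho)-\Tr\rho'\log\rho$. By positivity of relative entropy this is at least $S(\rho')-S(\rho)$.
\end{proof}

\begin{lem}\label{lem:BOX}
Let $\omega$ be an invariant state of finite energy.
\begin{itemize}
\item[(a)] There are density matrices $\omega^n$ on $\Fo_{\Lambda_n}$ that agree with $\omega$ off the outermost layer of cells and satisfy $F_n(\omega^n)\le n^\nu f(\omega)+o(n^\nu)$.
\item[(b)] If $\omega$ is locally stable, then $n^\nu f(\omega)\le F_n^0+o(n^\nu)$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\Lambda=\Lambda_n$. Let $\Lambda^-$ and $\Lambda^+$ be the cubes with one layer of cells removed and added. The cutoffs below have gradients bounded uniformly in $n$.

(a) Take $g\in C_c^\infty(\Lambda)$ with $0\le g\le1$ and $g=1$ on $\Lambda^-$. Apply the localization (\ref{eq:LOSS}) to the density matrix of $\omega$ on $\Fo_\Lambda$, and call the result $\omega^n$. Since $\omega$ is even, it is unchanged on $\Lambda^-$.

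The kinetic energy of $\omega^n$ is $\|\nabla(g\,a(\cdot)\Omega)\|^2$. Its pair energy is the expectation in $\omega$ of $\sum_{\{x,y\}}g(x)^2g(y)^2V(x-y)$. By invariance and dominated convergence, its total energy is $n^\nu e(\omega)+o(n^\nu)$. By the Araki--Lieb triangle inequality, and (\ref{eq:ENT}) for the layer,
\[
S(\omega^n)\ge S_{\Lambda^-}(\omega)-O(n^{\nu-1}).
\]

(b) Regular wave functions are a form core for $H_\Lambda$ (Appendix \ref{app:COLL}). Truncate the Gibbs state and approximate its eigenvectors in form norm. This gives a density matrix $\tau=\sum_ap_a|\phi_a\ra\la\phi_a|$ of finite rank, with orthonormal regular $\phi_a$, such that $F_n(\tau)\le F_n^0+1$. By Proposition \ref{pro:REG} we may also arrange $\Tr\tau N_z\le C$ for all $z$.

Take a smooth $0\le g\le1$ that vanishes within distance $1/3$ of $\Lambda$ and equals one outside $\Lambda^+$. The operators $X_e$ of (\ref{eq:LOSS}) leave $\Lambda$ empty. With the vacuum $|0\ra$ of $\Fo_\Lambda$, put
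\[
X_{a,e}=\sqrt{p_a}\,\bigl(|\phi_a\ra\la0|\otimes1\bigr)X_e\in\Al_{\Lambda^+}.
\]
Then $\sum X_{a,e}^*X_{a,e}=1$. Let $\omega'$ be the resulting state. Its configuration is the union of the thinned configuration of $\omega$ and an independent one drawn from $\tau$. Moreover
\[
a(x)X_{a,e}=\pm\,g(x)X_{a,e}\,a(x)+\sqrt{p_a}\,\bigl(|a(x)\phi_a\ra\la0|\otimes1\bigr)X_e ,
\]
and the two terms have disjoint supports in $x$. It follows that $\omega'$ is tempered.

In $\omega'(H(\Lambda^+))$, the particles of $\tau$ alone contribute $\Tr\tau H_\Lambda$. The surviving particles of $\omega$ alone contribute $O(n^{\nu-1})$. Mixed pairs are at distance at least $1/3$, so they contribute at most
\[
C\sum_{z\in\Lambda,\ z'\notin\Lambda}\la z-z'\ra^{-\sigma}=o(n^\nu).
\]
On the other hand $\omega(H(\Lambda^+))=n^\nu e(\omega)+o(n^\nu)$. Finally, the density matrix of $\omega'$ on $\Fo_\Lambda\otimes\Fo_{\Lambda^+\setminus\Lambda}$ is a product with first factor $\tau$, so $S_{\Lambda^+}(\omega')\ge S(\tau)$. Now (\ref{eq:LS}) with $I=J=\Lambda^+$ gives
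\[
S(\tau)-S_{\Lambda^+}(\omega)\le\beta\bigl(\Tr\tau H_\Lambda-n^\nu e(\omega)\bigr)+o(n^\nu),
\]
which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:EQ}]
Tempered invariant states have finite energy. Proposition \ref{pro:LS} gives (ii)$\Rightarrow$(iii). If $\omega$ satisfies (iii) and $\varphi$ is any invariant state of finite energy, Lemma \ref{lem:BOX} gives
\[
f(\omega)\le\liminf n^{-\nu}F_n^0\le\limsup n^{-\nu}F_n^0\le f(\varphi).
\]
This proves (iii)$\Rightarrow$(i). An invariant KMS state exists by Proposition \ref{pro:COMP}, so the same chain shows that $n^{-\nu}F_n^0\to\min f$.

Now let $\omega$ satisfy (i), and suppose $\omega\notin\KK$. By Proposition \ref{pro:COMP} and the Hahn--Banach theorem there is a local self-adjoint $P$ with
\begin{equation}\label{eq:SEP}
\omega(P)<\min_{\varphi\in\KK}\varphi(P).
\end{equation}
By Lemma \ref{lem:TEMP}(d), applied to $\KK\cup\{\omega\}$, we may take $P$ to be a self-adjoint test operator. Since $\omega$ is even and $\Theta$ preserves $\KK$, we may replace $P$ by its even part.

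By Lemma \ref{lem:BOX}(a) and minimality, $\delta_n:=n^{-\nu}(F_n(\omega^n)-F_n^0)\to0$. Choose $\eps_n\downarrow0$ with $\delta_n/\eps_n\to0$. Let $\rho_n$ be the Gibbs state of $H_{\Lambda_n}+\eps_nP_{\Lambda_n}$. The variational principle in finite volume gives
\[
F_n^0+\eps_n\rho_n(P_{\Lambda_n})
\le F_n(\rho_n)+\eps_n\rho_n(P_{\Lambda_n})
\le F_n(\omega^n)+\eps_n\omega^n(P_{\Lambda_n}).
\]
Hence $n^{-\nu}\rho_n(P_{\Lambda_n})\le\omega(P)+o(1)$. Only $o(n^\nu)$ sites lie within $\sqrt n$ of the boundary. So there is a site $z_n$ at a greater distance from it with $\rho_n(P_{z_n})\le\omega(P)+o(1)$.

Translate $z_n$ to the origin. The translated containers tend to $\R^\nu$. By Proposition \ref{pro:COMP}, a subsequence of the translated states converges to some $\varphi\in\KK$. Then $\varphi(P)\le\omega(P)$, contrary to (\ref{eq:SEP}). Thus $\omega\in\KK$, and (ii) holds.
\end{proof}

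\noindent\emph{Remark 1.}
The proof shows that all minimizers of $f$ obey the same bounds $C_k^*$. These play the role of Ruelle's bounds \cite{Ru1} for classical gases.

\medskip\noindent\emph{Remark 2.}
For states that are not invariant we have shown only that the KMS condition implies local stability. We do not claim the converse in that case.

\section{On the centers of temperature states and fermion grading symmetry}

In this section the particles are fermions. As in \cite{M}, the argument rests on the anticommutation of distant odd elements. The thermal input is Lemma \ref{lem:CONT}(b).

\begin{proof}[Proof of Theorem \ref{thm:EVEN}]
First let $\omega$ be an even KMS state, so that $\Theta$ extends to $\vM_\omega$. Let $u_z$ be the lattice translates of $a(\phi)+a(\phi)^*$, where $\phi$ is a one-particle unit vector of bounded support. They are odd self-adjoint unitaries. We claim that an odd $Y\in\vM_\omega$ vanishes if it commutes with $u_z$ for all large $z$.

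Fix $\delta>0$, and let $C$ be the constant of Lemma \ref{lem:CONT}(b) for the $u_z$. Let $Y_0$ be an odd local element with $\|Y_0\|\le\|Y\|$. For large $z$ it anticommutes with $u_z$, so
\[
2u_zY=u_z(Y-Y_0)+(Y-Y_0)u_z .
\]
Apply this to $\Omega$, and approximate $u_z\Omega$ by means of the commutant as in Lemma \ref{lem:CONT}(b). We get
\[
2\|Y\Omega\|\le(1+C)\|(Y-Y_0)\Omega\|+2\delta\|Y\| .
\]
By Kaplansky's theorem the first term on the right can be made arbitrarily small. Letting $\delta\to0$ afterwards gives $Y\Omega=0$, and hence $Y=0$.

The claim shows that the centers of $\vM_\omega$ and of $\vM_{I^c}:=\pi_\omega(\Al_{I^c})''$ are even. An even central element of $\vM_{I^c}$ also commutes with $\Al_I$, so it is central in $\vM_\omega$.

For the converse, take homogeneous matrix units $e_{jk}$ of $\Al_I$, with $e_{00}$ the vacuum projection. The map $E(X)=\sum_je_{j0}Xe_{0j}$ is normal and fixes the center of $\vM_\omega$. Let $A\in\Al_I$ and $A'\in\Al_{I^c}$. If both are even, $E(AA')$ is a multiple of $A'$. If both are odd, it is zero. Such products span a $\sigma$-weakly dense subspace of the even part of $\vM_\omega$. Hence the center of $\vM_\omega$ lies in $\vM_{I^c}$, and the two centers coincide.

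Finally let $\omega$ be any KMS state. Then $\omega\Theta$ is a KMS state, and $\vM_\omega\oplus\vM_{\omega\Theta}$ is a thermal extension of the even state $\bar\omega=\frac12(\omega+\omega\Theta)$. By Proposition \ref{pro:DYN}, $\vM_{\bar\omega}$ is an $\alpha$-invariant subalgebra of it. So $\omega$ and $\bar\omega$ define normal states of $\vM_{\bar\omega}$ that satisfy the KMS condition for the same group, and $\omega\le2\bar\omega$. Therefore $\omega=\bar\omega(Z\,\cdot\,)$ for a central element $Z$ (Proposition 5.3.29 of \cite{BR}). We have just seen that $Z$ is even. Hence $\omega$ is even.
\end{proof}

\noindent\emph{Remark 3.}
Apply Theorem \ref{thm:EVEN} to the average of two disjoint KMS states. The central projection that separates them belongs to the center of every outside system. They are therefore disjoint with respect to the quasi-local structure in the sense of \cite{M}. For the KMS states of these gases, Moriya's criterion of spontaneous symmetry breaking thus agrees with the conventional one.

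\appendix
\section{Appendix}

\subsection{Weighted superstability}\label{app:SS}

We prove (\ref{eq:SS}). Take $z_0=0$ and $\eta\le1$. Then $w$ varies by a bounded factor on each cell. Write
\[
w(x)+w(y)=2\min\{w(x),w(y)\}+|w(x)-w(y)| .
\]
Apply V1 to $\gamma\cap\{w>s\}$ and integrate over $0<s<1$. This gives
\[
\sum_{\{x,y\}}2\min\{w(x),w(y)\}V(x-y)\ge c\sum_zw(z)N_z^2-2c_2N_w ,
\]
with $c>0$ independent of $\eta$.

Let $m_{zz'}$ be the supremum of $|w(x)-w(y)|$ on $Q_z\times Q_{z'}$. We have $V(x)\ge-C\la x\ra^{-\sigma}$ and $2N_zN_{z'}\le N_z^2+N_{z'}^2$. So the remaining part is at least
\[
-C\sum_zN_z^2\sum_{z'}m_{zz'}\la z-z'\ra^{-\sigma}.
\]
We show that the inner sum is $o(1)w(z)$ as $\eta\to0$, uniformly in $z$.

For $|z-z'|\le1/\eta$ we have $m_{zz'}\le Cw(z)\min\{1,\eta\la z-z'\ra\}$, and dominated convergence applies. For $|z-z'|>1/\eta$ we use $\la z-z'\ra^{-\sigma}\le C\eta^\sigma w(z-z')$ and $m_{zz'}\le C(w(z)+w(z'))$, together with
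\[
w(z')w(z-z')\le2^\sigma w(z)\bigl(w(z')+w(z-z')\bigr),\qquad\sum_zw(z)\le C\eta^{-\nu}.
\]
This part is at most $C\eta^{\sigma-\nu}w(z)$.

For small $\eta$, the left side of (\ref{eq:SS}) is therefore at least $\frac c2\sum w(z)N_z^2-CN_w$. The Schwarz inequality $N_w^2\le C\eta^{-\nu}\sum w(z)N_z^2$ completes the proof.

\subsection{Collisions in the singular case}\label{app:COLL}

\emph{The field equation.} Let $\Psi$ and $\Psi'$ be the $(n+1)$- and $n$-particle components of two eigenvectors of $H'$. Let $u=\phi\otimes\Psi'$ with $\phi\in C_c^\infty(\Lambda)$. Let $\mathfrak q_0$ be the form $\mathfrak q$ without the term $\Phi$. Equation (\ref{eq:FIELD}) follows, by summing over $n$, from
\[
\mathfrak q_0(u,\Psi)=\la u,(H_\Lambda-\Phi)\Psi\ra .
\]
This identity holds with $(1-G^\delta)u$ in place of $u$, because $\Phi$ is bounded on the support of that function. The right side converges as $\delta\to0$, since $\Phi\Psi\in L^2$ by Step 3 of Proposition \ref{pro:REG}. The missing part of the left side is
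\[
\mathfrak q_0(G^\delta u,\Psi)=\mathfrak q_0(G^\delta u,G^{2\delta}\Psi).
\]
The form norm of $G^\delta u$ is $O(\delta^{-1})$. That of $G^{2\delta}\Psi$ is $O(\delta^2)$, by (\ref{eq:IMS}) and $\pi(\delta)=O(\delta^8)$. So the missing part tends to zero.

\medskip\noindent
\emph{The Leibniz rule.} In Step 4, first replace $V$ in $\Phi$ by $(1-\theta_\delta)V$. The derivatives of the resulting smooth function $\Phi_\delta$ are bounded by powers of $M$, uniformly in $\delta$. Since $\Phi_\delta\xi\to\Phi\xi$ in $L^2$, the $H^j$-bound passes to $\Phi\xi$.

\medskip\noindent
\emph{The form core.} By V3, a function $\Psi$ in the form domain satisfies $|x_i-x_j|^{-1}\Psi\in L^2$. Hence $\Psi\prod_{i<j}(1-\theta_\delta(x_i-x_j))\to\Psi$ in form norm. For fixed $\delta$ the potential is bounded on the support of the cutoff. We may therefore replace $\Psi$ in this product by an $H_0^1$-approximation from $C_c^\infty(\Lambda^n)$ with the same symmetry. The result is regular.

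\end{document}
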